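\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newenvironment{stm}[1]{\par\medskip\noindent{\bf #1: }\itshape}{\par\medskip}
\newenvironment{pf}{\par\noindent{\bf Proof: }}{\hfill$\Box$\par\medskip}
\def\Z{{\bf Z}}
\def\Q{{\bf Q}}
\def\M{{\cal M}}
\def\cZ{{\cal Z}}
\def\U{{\cal U}}
\def\A{{\cal A}}
\def\cR{{\cal R}}
\def\GW{{\rm GW}}
\def\BPS{{\rm BPS}}

\begin{document}
\begin{center}
{\LARGE Castelnuovo bounds and pseudo-holomorphic curves}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}

Gromov's compactness theorem controls pseudo-holomorphic curves whose area and genus are both bounded. Accordingly, Gromov--Witten theory has been built one genus at a time. The invariants were first defined for semi-positive manifolds by Ruan and Tian. In 1996 that restriction was lifted by Fukaya--Ono, Li--Tian, Siebert and Ruan \cite{R}. Ruan's construction also covers families and group actions. In this article we show that, for a given homology class, the resulting primary invariants of all genera are determined by a list of integers whose length is at most quadratic in the area.

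Let us recall the setting of \cite{R}. Let $Y\to B$ be a fiber bundle with closed oriented base and closed fiber $V$ of dimension $2n$. Let $\omega$ be a closed 2-form on $Y$ which is symplectic on the fibers. Theorem A of \cite{R} provides deformation invariants $\Psi^Y_{(A,g,k)}(K;\alpha_1,\dots,\alpha_k)$. We take $K=1$ and drop it from the notation. We assume $\omega(A)>0$, so that all $g,k\geq0$ are allowed. Without marked points, the virtual dimension is
\begin{equation}
d=2c_1(A)+2(3-n)(g-1)+\dim B,
\end{equation}
where $c_1$ refers to the vertical tangent bundle. If $n\neq3$, at most one genus contributes for given $A$ and homogeneous $\alpha_i$. If $n=3$, Ruan's theorem gives an infinite sequence of rational numbers and says nothing about how they are related.

Gopakumar and Vafa \cite{GV} predicted that this sequence is encoded by finitely many integers, the BPS numbers. Pandharipande \cite{P} extended the prediction to classes with $c_1(A)>0$. For a single symplectic manifold, integrality was proved by Zinger \cite{Z} when $c_1(A)>0$ and by Ionel and Parker \cite{IP} when $c_1(A)=0$. Finiteness was proved by Doan and Walpuski \cite{DW2} for positive or primitive classes, and by Doan, Ionel and Walpuski \cite{DIW} in general. These finiteness proofs rest on compactness theorems for currents, and they give no estimate of the genus at which the BPS numbers stop.

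In algebraic geometry one expects a quadratic estimate, because of Castelnuovo's bound for the genus of a projective curve. It was established for the quintic by Liu and Ruan \cite{LR}, and for Calabi--Yau threefolds of Picard number one by Liu \cite{L}. Their method is to count sheaves and then use the correspondence with GW-invariants, which is known for complex threefolds with nef anticanonical class by the work of Pardon \cite{Pa2}. This route is not available for a general symplectic manifold. There, even the question whether the area of a simple curve bounds its genus was, to my knowledge, answered above dimension four only under genericity or rigidity assumptions on the almost complex structure; see \cite{DW1}.

Three problems thus remain: (i) to bound the genus by the area for an arbitrary almost complex structure; (ii) to prove the quadratic bound for the BPS numbers of symplectic manifolds; (iii) to do this for the families and group actions of \cite{R}. We solve the first two, and the third under the following condition. Call a family of 6-manifolds {\em nef} if it has a compatible almost complex structure for which no fiber contains a curve with $c_1<0$. By transversality, this is automatic when $\dim B\leq1$. In particular, {\em every closed symplectic 6-manifold is a nef family over a point}. Over an arbitrary base, the condition holds if $c_1=\lambda[\omega]$ on the fiber with $\lambda\geq0$.

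\begin{stm}{Theorem A (Theorem 4.5)}
Let $Y\to B$ be a nef family of closed symplectic 6-manifolds. There is a constant $\kappa$ with the following property. For any $\alpha_1,\dots,\alpha_k\in H^*(Y,\Z)$ there are integers $n_{A,g}$ such that
\begin{equation}\label{fano}
\sum_g\Psi^Y_{(A,g,k)}(\alpha_1,\dots,\alpha_k)u^{2g-2}
=\Big(\frac{\sin(u/2)}{u/2}\Big)^{c_1(A)}\sum_g n_{A,g}\Big(2\sin\frac u2\Big)^{2g-2}
\end{equation}
if $c_1(A)>0$,
\begin{equation}\label{cy}
\sum_g\Psi^Y_{(A,g,k)}(\alpha_1,\dots,\alpha_k)u^{2g-2}
=\sum_{lA'=A}l^{k-1}\sum_g n_{A',g}\Big(2\sin\frac{lu}2\Big)^{2g-2}
\end{equation}
if $c_1(A)=0$, and in both cases
\begin{equation}\label{main}
n_{A,g}=0\quad\mbox{for}\quad g\geq(\kappa\,\omega(A)-1)^2 .
\end{equation}
\end{stm}

The relations (\ref{fano}) and (\ref{cy}) are triangular. Hence the invariants of genus less than $(\kappa\omega(A)-1)^2$, in the classes dividing $A$, determine the invariants of $A$ in every genus. The exponent 2 is optimal: the quintic has nonzero BPS numbers in degree $e$ and genus $(e^2+5e+10)/10$ for all large $e$ divisible by 5 \cite{LR}.

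The geometric input is the answer to problem (i), which holds in every dimension.

\begin{stm}{Theorem B (Theorem 2.6)}
Let $(V,J)$ be a closed almost complex manifold, and let $\omega$ be a 2-form, not necessarily closed, which tames $J$. There is a constant $\kappa$ such that every simple $J$-holomorphic curve $C$ satisfies
$$g(C)<\Big(\kappa\int_C\omega-1\Big)^2 .$$
The same constant works for all almost complex structures near $J$, and it can be chosen uniformly in a compact family.
\end{stm}

Theorem A holds with the constant produced by the proof of Theorem B. This constant depends only on the fibers, so we can pass to classifying spaces.

\begin{stm}{Theorem C (Theorem 5.1)}
Let a compact connected group $G$ act in a Hamiltonian way on a closed symplectic 6-manifold $V$. Suppose that some invariant compatible almost complex structure has no curve with $c_1<0$. Then Theorem A holds for the equivariant GW-invariants of $V$, with $n_{A,g}\in{\rm Hom}(H_*(BG,\Z),\Z)$.
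\end{stm}

Let us outline the proofs. A Chern--Weil estimate shows that the number of times a curve in $V\times V$ meets the diagonal is at most a constant times its area. We apply this to all algebraic curves in the surface $C\times C$. It follows that a certain divisor class on $C\times C$ is ample, and Theorem B says that its square is positive. Estimates of this kind along the diagonal are familiar in K\"ahler geometry, for instance from Hwang and To \cite{H}. The point here is that integrability is not needed.

Theorem B does not by itself imply (\ref{main}), since multiple covers also contribute to the BPS numbers. Ionel and Parker compute these contributions by deforming $J$ near each curve to an explicit model. The deformations are large and create new curves, so the process has to be repeated, and control of $\kappa$ is lost. Our remedy is a condition on a single curve which survives the deformation and passes, with no loss in the constant, to all curves near its multiples.

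The model and its contribution are taken from \cite{IP} and \cite{BP}. The use of cycle spaces and Allard's theorem follows \cite{DIW}. Generating the top cohomology of a cycle space by generic points is an idea of Pardon \cite{Pa2}. We also use Wendl's super-rigidity theorem \cite{W}. We do not determine the best $\kappa$, and we do not treat classes $K$ of positive degree or families which are not nef.

Section 2 contains the estimate along the diagonal and Theorem B. Section 3 studies the neighborhood of an embedded curve. Theorem A is proved in section 4, and Theorem C in section 5.

\section{Barriers for almost complex manifolds}

A curve is a nonconstant pseudo-holomorphic map from a closed connected Riemann surface. It is simple if it is not a multiple cover, and we then denote it by its domain. A 2-form $\Omega$ is {\em positive} if $\Omega(v,Jv)>0$ for $v\neq0$. We put $d^cf=-df\circ J$. The subscripts in $\omega_1,\omega_2$ indicate pull-backs from the factors of a product. For a unitary connection $\nabla$, we denote the curvature by $R$ and put $\nabla_v^{0,1}=\frac12(\nabla_v+i\nabla_{Jv})$. Hermitian products are linear in the first variable.

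\begin{stm}{Lemma 2.1}
Let $F$ be a complex subbundle of a Hermitian bundle with unitary connection, and let $R^F$ be the curvature of the induced connection. For a section $s$ of $F$,
$$\langle iR^F(v,Jv)s,s\rangle\leq\langle iR(v,Jv)s,s\rangle+2|(\nabla^{0,1}_vs)^\perp|^2,$$
where $\perp$ denotes the component orthogonal to $F$.
\end{stm}

\begin{pf}
Put $\beta_v=(\nabla_vs)^\perp$. The Gauss equation reads
$$\langle iR^F(v,w)s,s\rangle=\langle iR(v,w)s,s\rangle+2\,{\rm Im}\langle\beta_v,\beta_w\rangle.$$
Write $\beta_v=\beta'+\beta''$ and $\beta_{Jv}=i\beta'-i\beta''$. Then $\beta''=(\nabla_v^{0,1}s)^\perp$ and ${\rm Im}\langle\beta_v,\beta_{Jv}\rangle=|\beta''|^2-|\beta'|^2$.
\end{pf}

Let $(U,J)$ be an almost complex manifold. Give $U\times U$ the product structure, and let $\Delta$ be the diagonal. Near $\Delta$, choose a Hermitian metric and a unitary connection on $E=pr_1^*TU$. Choose also a section $\delta$ of $E$ which vanishes exactly on $\Delta$ and satisfies $\nabla_{(v,w)}\delta=w-v$ there. An example is $\delta(x,y)=\exp_x^{-1}y$.

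The derivative of $\delta$ along $\Delta$ is complex linear, so $\nabla^{0,1}\delta$ vanishes on $\Delta$. By Hadamard's lemma,
\begin{equation}\label{b}
\nabla^{0,1}_v\delta=b_v(\delta)
\end{equation}
near $\Delta$, for a smooth tensor $b$ which is real linear on $E$. For a unit vector $e\in E$, put
\begin{equation}\label{Q}
Q(v,e)=\frac1{2\pi}\Big(\langle iR(v,Jv)e,e\rangle+2|b_v(e)|^2\Big).
\end{equation}
Away from $\Delta$ we have the angular form
$$\vartheta=\frac1{2\pi}\frac{{\rm Im}\langle\nabla\delta,\delta\rangle}{|\delta|^2}.$$
If $F$ is the complex line spanned by $\delta$, then $2\pi\,d\vartheta=-iR^F$. Lemma 2.1 gives
\begin{equation}\label{lower}
d\vartheta(v,Jv)\geq-Q(v,\delta/|\delta|).
\end{equation}
Thus $d\vartheta$ is bounded below on complex lines, although it is unbounded in general.

\begin{stm}{Definition 2.2}
A barrier on $(U,J)$ consists of the above data, a cut-off function $\chi$ equal to 1 near $\Delta$, and a 2-form $\eta$ on $U\times U$, such that
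\begin{description}
\item[(B1)] $\eta+d(\chi\vartheta)$ is positive away from $\Delta$;
\item[(B2)] at each point of $\Delta$, $\eta(v,Jv)>Q(v,e)$ for all nonzero $v\in T(U\times U)$ and all unit vectors $e$.
\end{description}
\end{stm}

By (\ref{lower}), condition (B2) at a point implies (B1) near that point.

\begin{stm}{Lemma 2.3}
(i) If $V$ is closed and $\omega$ is positive, then $(V,J)$ has a barrier with $\eta=\kappa(\omega_1+\omega_2)$ for all large $\kappa$.

(ii) Suppose that $(U,J)$ has a barrier and $U'\subset U$ is open and relatively compact. For every $J'$ sufficiently $C^\infty$-close to $J$, there is a barrier on $(U',J')$ with the same $\eta$.
\end{stm}

\begin{pf}
For (i), choose the other data arbitrarily. The function $Q$ is bounded on unit vectors, and $d\chi\wedge\vartheta$ is smooth. So (\ref{lower}) gives the claim.

For (ii), identify the complex bundle $(TU,J')$ with $(TU,J)$ by $\Phi=\frac12(1-JJ')$. Keep the metric and the connection, and replace $\delta$ by $\Phi\delta$. The tensor $b$ changes little on a fixed neighborhood of $\Delta$ over $\overline{U'}$. Hence (B2) and (B1) persist on a fixed smaller neighborhood. On its complement (B1) is an open condition.
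\end{pf}

Let $f:C\to U$ be a curve, and let $D_C$ be the linearized Cauchy--Riemann operator on $f^*TU$. Pull back $\nabla$ and $b$ by the map $(f,f):C\to\Delta$. Then
\begin{equation}\label{lin}
D_C=\nabla^{0,1}-b.
\end{equation}
To see this, take a variation $f_t$ of $f$ with derivative $\xi$, and put $w=(f,f_t)$. The chain rule gives $\nabla^{0,1}(w^*\delta)=\nabla^{0,1}_{\partial w}\delta+\nabla^{1,0}_{\bar\partial w}\delta$. Its derivative at $t=0$ is $\nabla^{0,1}\xi=b(\xi)+D_C\xi$.

On the algebraic surface $C\times C$, let $F_1,F_2$ be the fiber classes and $\Delta_C$ the diagonal. For real $a$, put
\begin{equation}\label{H}
H_a=a(F_1+F_2)-\Delta_C,\qquad\mbox{so that}\quad H_a^2=2\big((a-1)^2-g(C)\big).
\end{equation}
These classes are classical; see \cite[\S1.5]{La}.

\begin{stm}{Definition 2.4}
Let $D$ be a real Cauchy--Riemann operator on a complex vector bundle over $C$. A Hermitian metric and a unitary connection determine $b=\nabla^{0,1}-D$, and hence $Q$ by (\ref{Q}). Let $\nu(D)$ be the infimum of $\int_C\sigma$, over all such choices and all smooth 2-forms $\sigma$ with $\sigma(v,Jv)\geq Q(v,e)$ for every $v$ and every unit $e$.

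A simple curve $C$ is $a$-bounded if $H_a$ is ample and $\nu(D_C)<2a$.
\end{stm}

Since $H_a\cdot F_1=a-1$, an $a$-bounded curve satisfies
\begin{equation}\label{genus}
a>1,\qquad g(C)<(a-1)^2.
\end{equation}

\begin{stm}{Proposition 2.5}
Let $f:C\to U$ be a simple curve in a manifold with a barrier. Suppose that $(f\times f)^*\eta$ is closed and represents $a(F_1+F_2)$. Then $C$ is $a$-bounded.
\end{stm}

\begin{pf}
Let $\omega'$ be a positive form on $U$. For small $\epsilon>0$, conditions (B1) and (B2) still hold over the compact set $f(C)\times f(C)$ for $\eta'=\eta-\epsilon(\omega'_1+\omega'_2)$. The pull-back of $\eta'$ represents $a'(F_1+F_2)$ with $a'<a$. By (B2) and (\ref{lin}), we may take $\sigma=(f,f)^*\eta'$ in Definition 2.4. Hence $\nu(D_C)\leq2a'<2a$.

It remains to show that $H_{a'}$ is nef. Then $H_a$ is the sum of a nef class and an ample class, and so is ample.

Let $\Gamma\neq\Delta_C$ be an irreducible algebraic curve in $C\times C$. Let $w:\tilde\Gamma\to U\times U$ be the pseudo-holomorphic map induced on its normalization. A simple curve is injective outside a countable set \cite[\S2.5]{MS}, so the image of $w$ does not lie in $\Delta$.

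By (\ref{b}), the section $w^*\delta$ satisfies a linear Cauchy--Riemann equation where it is defined. By unique continuation \cite[\S2.3]{MS}, it has finitely many zeros $p$, each of finite order $k_p$. The leading Taylor term at $p$ is holomorphic, of the form $cz^{k_p}$ with $c\neq0$. Hence $w^*\vartheta-\frac{k_p}{2\pi}d\arg z$ is bounded near $p$. Integrate (B1) over the complement of small discs around the zeros, and let the discs shrink. By Stokes' theorem,
$$\sum_pk_p\leq\int_{\tilde\Gamma}w^*\eta'=a'(F_1+F_2)\cdot\Gamma.$$
Near $\Delta_C$ we have $|\delta(f(x),f(y))|\leq{\rm const}\cdot{\rm dist}(x,y)$. So each point of $\tilde\Gamma$ over $\Delta_C$ is a zero, and $k_p$ is at least the local intersection number with $\Delta_C$. Therefore $H_{a'}\cdot\Gamma\geq0$.

Taking $\Gamma$ to be a fiber gives $a'\geq1$. Then also $H_{a'}\cdot\Delta_C=2a'-2+2g(C)\geq0$.
\end{pf}

\begin{stm}{Theorem 2.6}
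Let $\kappa$ be as in Lemma 2.3(i). For every $J'$ near $J$, every simple $J'$-holomorphic curve $C$ in $V$ is $a$-bounded with $a=\kappa\int_C\omega$. In particular, Theorem B holds.
\end{stm}

\begin{pf}
Combine Lemma 2.3, Proposition 2.5 and (\ref{genus}), noting that $f^*\omega$ is closed because $C$ is a surface. For a compact family, cover the base by finitely many small open sets and take the largest constant.
\end{pf}

\section{Barriers near an embedded curve}

This section has two aims. We first prove a converse to Proposition 2.5. We then deform an $a$-bounded curve to the model of Ionel and Parker without changing $a$.

\begin{stm}{Proposition 3.1}
An embedded $a$-bounded curve $C$ has a tubular neighborhood $r:U\to C$ with a barrier for which $\eta$ is closed and represents $(r\times r)^*a(F_1+F_2)$.
\end{stm}

\begin{pf}
Take a metric, a connection and a form $\sigma$ as in Definition 2.4, with $\int_C\sigma<2a$. Extend the metric and the connection to $TU$, and pull them back to $E$.

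Near $\Delta_C$, the line bundle ${\cal O}(\Delta_C)$ is smoothly isomorphic to $pr_1^*TC$. We can choose the isomorphism so that the canonical section $s$ agrees with $\exp_x^{-1}y$ to first order along $\Delta_C$. Their difference, pulled back by $r\times r$, vanishes to second order along $\Delta$. So we may choose $\delta$ equal to $s$ on $C\times C$. We now construct $\eta$ in three steps.

{\em Step 1: along $\Delta_C$.} Choose a 2-form $\rho$ on $C$ with $\int_C\rho=a$ and $2\rho>\sigma$, and put $\eta_0=\rho_1+\rho_2$. By (\ref{lin}), the inequality (B2) holds for $\eta_0$ and for $v$ tangent to $\Delta_C$. Replace $\nabla$ by $\nabla+i\lambda\,d^c|\delta|^2$. This does not change $b$ on $\Delta$, and it lowers $Q((v_1,v_2),e)$ there by $\frac{2\lambda}{\pi}|v_2-v_1|^2$. For large $\lambda$, (B2) then holds for all nonzero $v$ tangent to $C\times C$.

{\em Step 2: on $C\times C$.} Here $\delta$ spans the line bundle $pr_1^*TC$, and $-d\vartheta$ is the Chern form of the induced connection. So the closed form $\Omega_0=\eta_0+d\vartheta$ extends smoothly across $\Delta_C$. It is positive on a neighborhood of $\Delta_C$, by (\ref{lower}) and Step 1. Its integral over $\Delta_C$ is $2a-\deg TC=H_a\cdot\Delta_C$.

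Since $H_a$ is ample, it contains a K\"ahler form $\Omega'$. Choose a function $\varphi$ on $C\times C$ such that $\Omega'+dd^c\varphi$ and $\Omega_0$ have the same pull-back to $\Delta_C$. Fix a metric on ${\cal O}(\Delta_C)$. For large $\lambda'$, the function $\varphi+\lambda'|s|^2$ is strictly $\Omega'$-plurisubharmonic on a closed neighborhood of $\Delta_C$. For small $\epsilon$, so is $\epsilon\log|s|+c$ away from $\Delta_C$. Take $c$ so large that the second function is the greater one on the boundary of that neighborhood. Their regularized maximum is then a smooth function on $C\times C$. Adding its $dd^c$ to $\Omega'$, we get a K\"ahler form $\Omega''$ in the class $H_a$ with the same pull-back to $\Delta_C$ as $\Omega_0$.

By the relative Poincar\'e lemma, $\Omega_0-\Omega''=d\gamma$ near $\Delta_C$, with $|\gamma|=O(|s|)$. Choose a logarithmic cut-off function $\beta$, equal to 1 near $\Delta_C$ and of small support, for which $|s||d\beta|$ is small. Then
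$$\Omega=\Omega''+d(\beta\gamma)=\beta\Omega_0+(1-\beta)\Omega''+d\beta\wedge\gamma$$
is positive and equals $\Omega_0$ near $\Delta_C$. The smooth extension of $d(\chi\vartheta)$ to $C\times C$ represents $-\Delta_C$. Hence $\hat\eta=\Omega-d(\chi\vartheta)$ is closed, represents $a(F_1+F_2)$, and equals $\eta_0$ near $\Delta_C$.

{\em Step 3: normal directions.} Let $\tau=dd^c({\rm dist}(\cdot,C)^2)$. At points of $C$, $\tau(v,Jv)\geq0$, with equality only for $v\in TC$. Put
$$\eta=(r\times r)^*\hat\eta+\lambda''(\tau_1+\tau_2).$$
For large $\lambda''$, Step 1 gives (B2) at the points of $\Delta_C$ for all $v$. Then (B1) holds at the nearby points of $C\times C$. The rest of $C\times C$ is compact, and by Step 2 we obtain (B1) there after increasing $\lambda''$. Finally, shrink $U$.
\end{pf}

Together with Lemma 2.3(ii) and Proposition 2.5, this gives the inheritance property on which the proof of Theorem A depends.

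\begin{stm}{Corollary 3.2}
Let $C$ be an embedded $a$-bounded $J$-holomorphic curve. It has a tubular neighborhood $U$ such that, for all $J'$ near $J$, every simple $J'$-holomorphic curve in $U$ of degree $l$ over $C$ is $la$-bounded.
\end{stm}

Next we need two facts about holomorphic bundles. The maximal slope of such a bundle is the largest value of $\deg F/{\rm rank}\,F$ over its nonzero holomorphic subbundles $F$.

\begin{stm}{Lemma 3.3}
If $D$ is complex linear, then $\nu(D)$ is the maximal slope of the holomorphic bundle which it defines.
\end{stm}

\begin{pf}
Let $F$ be a holomorphic subbundle. For a section $e$ of $F$ we have $(\nabla^{0,1}e)^\perp=b(e)^\perp$. Summing Lemma 2.1 over an orthonormal frame of $F$ and integrating, we get $\deg F\leq\nu(D)\,{\rm rank}\,F$.

Conversely, refine the Harder--Narasimhan filtration to one with stable quotients. Give each quotient a metric of constant central curvature \cite{NS}, and choose a smooth splitting. Rescaling the metrics of the summands makes the off-diagonal part of $D$ as small as we wish. The Chern connection then has $b=0$, and its curvature is close to that of the direct sum. This gives the opposite inequality.
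\end{pf}

\begin{stm}{Lemma 3.4}
Let $C$ have genus $h$, and let $L$ be a line bundle of degree $h-1$. A general extension $0\to TC\to W\to L\oplus L\to0$ has maximal slope at most 2.
\end{stm}

\begin{pf}
Put $N=L\oplus L$. The subbundles of $W$ containing $TC$ have degree $2-2h$ in rank one, at most $1-h$ in rank two, and 0 in rank three. So a subbundle $F$ of rank $p$ and degree $e>2p$ projects injectively to a subsheaf of $N$. Only finitely many pairs $(p,e)$ occur.

A given subsheaf $F\subset N$ lifts to $W$ exactly when the extension class lies in the kernel of the surjection
$$H^1(N^*\otimes TC)\to H^1(F^*\otimes TC).$$
By Riemann--Roch, this kernel has codimension at least $e+3p(h-1)$. For $p=2$, the subsheaves have colength $2h-2-e$ and depend on $2(2h-2-e)$ parameters. For $p=1$, we have $h^0(F^*\otimes L)\leq h-e$, so they depend on at most $h+2(h-e)-1$ parameters. In both cases the number of parameters is smaller than the codimension.
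\end{pf}

From now on $(V,\omega)$ is a closed symplectic 6-manifold, and almost complex structures are compatible with $\omega$. For an embedded curve $C$, the operator $D_C$ restricts to the usual $\bar\partial$ on $TC$. It induces the normal operator $D^N_C$ on the normal bundle.

\begin{stm}{Definition 3.5 (\cite{W}, \cite{IP})}
An embedded curve with $c_1(C)=0$ is super-rigid if the pull-back of $D^N_C$ to every branched cover of $C$ is injective. It is elementary if, in addition, $D_C^N=D'\oplus D'$ for an operator $D'$ on a line bundle.
\end{stm}

\begin{stm}{Proposition 3.6}
Let $C$ be an embedded $a$-bounded $J$-holomorphic curve with $c_1(C)=0$. There is a path $J_t$, $0\leq t\leq1$, starting at $J$ and equal to $J$ along $C$, such that $C$ is $a$-bounded for every $J_t$ and elementary for $J_1$.
\end{stm}

\begin{pf}
Let $\A$ be the affine space of real Cauchy--Riemann operators on $W=TV|_C$ which restrict to $\bar\partial$ on $TC$.

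Let $S$ be a symmetric $J$-antilinear endomorphism of $TV$ vanishing along $C$. Then $Je^S$ is compatible with $\omega$, and passing to it adds the term $\xi\mapsto\frac12(\nabla_\xi S)|_{TC}$ to $D_C$. Every antilinear map $TC\to W$ extends to a symmetric antilinear endomorphism of $W$. Hence every path in $\A$ starting at $D_C$ is induced by a path $J_t$. The complex structure of $C$ does not change, so $H_a$ stays ample. We only have to find a suitable path in $\{D\in\A:\nu(D)<2a\}$.

First multiply the antilinear part of $D_C$ by $t$, with $t$ decreasing from 1 to 0. For a fixed metric and connection, this replaces $b(e)$ by
$$\frac{1+t}2\,b(e)-\frac{1-t}2\,i\,b(ie).$$
The curvature term in (\ref{Q}) is the same for $e$ and $ie$. By convexity, $\nu$ stays at most $\nu(D_C)$. We arrive at a complex linear operator $D_0$.

Choose $L$ with $L^2=K_C$. The normal bundle has degree $2g(C)-2$, so it is smoothly isomorphic to $L\oplus L$. By Lemmas 3.3 and 3.4, there is a complex linear $D_1\in\A$ which induces the holomorphic structure $L\oplus L$ and has $\nu(D_1)\leq2<2a$. On the complex line through $D_0$ and $D_1$, the operators of maximal slope at least $2a$ form a closed analytic subset, by semicontinuity. It is a proper subset, hence discrete, and we join $D_0$ to $D_1$ in its complement.

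The last step is that of \cite{IP}. Choose a metric on $L$ and an area form $dA$. Define the antilinear map $T:L\to\Lambda^{0,1}\otimes L$ by $s'\cdot Ts=\langle s',s\rangle\,dA$. Suppose that $\bar\partial s+\epsilon Ts=0$ on a branched cover, with $\epsilon>0$. Then $s^2$ is a $(1,0)$-form on the cover with $d(s^2)=-2\epsilon|s|^2dA$, and Stokes' theorem gives $s=0$. So adding to $D_1$ a lift of $\epsilon(T\oplus T)$ makes $C$ elementary. For small $\epsilon$ the condition $\nu<2a$ persists.
\end{pf}

\section{BPS numbers of a family of symplectic manifolds}

Let $Y\to B$ be a family of closed symplectic 6-manifolds with a compatible $J$. Besides closed bases, we allow relatively compact open subsets of a larger oriented base. Cohomology means \v Cech cohomology, with integer coefficients unless others are shown. For a class $A$, put $d=2c_1(A)+\dim B$.

Let $\cZ_A$ be the space of cycles $z=\sum_{i=1}^rm_iC_i$ of class $A$, where the $m_i$ are positive integers and the $C_i$ are distinct simple curves in one fiber, with connected union. We give it the topology of weak convergence of currents. Define the {\em complexity}
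$$c(z)=\Big(\sum_i\omega(C_i),\ -r,\ \sum_ig(C_i)\Big),$$
and order its values lexicographically.

\begin{stm}{Lemma 4.1}
The map $\cZ_A\to B$ is proper. The function $c$ is lower semicontinuous and takes finitely many values. In a convergent sequence whose terms and limit have the same complexity, the components converge smoothly with fixed multiplicities.
\end{stm}

\begin{pf}
By Theorem 2.6 and (\ref{genus}), the number, multiplicities and genera of the components are bounded. So Gromov's theorem applies to the components, and only finitely many homology classes occur. Any sequence lying over a convergent sequence in $B$ has a subsequence in which these data are constant and each component converges to a stable map. The images of these maps, with multiplicities, form the limit cycle.

The first entry of $c$ cannot increase in the limit. It is preserved only if the nonconstant components of the stable maps are simple and have distinct images. In that case $r$ cannot decrease. If $r$ is preserved too, each stable map has one nonconstant component, whose genus is at most the original one. If the genera are also preserved, stability excludes nodes.
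\end{pf}

The same argument applies when $J$ varies in a convergent sequence. It also shows that a cycle near $z$ is homologous to $z$ within any prescribed neighborhood of the support of $z$.

Call a simple curve {\em good} if it is embedded, regular in its fiber, and either has $c_1>0$ or is super-rigid. A {\em good cycle} is a cycle $mC$ with $C$ good, where $m=1$ if $c_1(C)>0$. We shall use the following four known facts.

\medskip\noindent
{\bf (F1) Virtual classes} (\cite[\S\S2,4]{R}; see \cite{Pa1}, \cite{Pa2} for this formulation). The virtual class of $\overline\M_A(Y,g,0)$ is a linear functional on $H^d_c(\overline\M_A(Y,g,0),\Q)$. It is deformation invariant, and it is compatible with restricting the family to a fiber and with forgetting marked points. Pulling classes back by the map to $\cZ_A$, we obtain
$$\GW_A:H_c^d(\cZ_A)\to\Q((u)),\qquad
\GW_A(\theta)=\sum_g\langle[\overline\M_A(Y,g,0)]^{vir},\theta\rangle u^{2g-2}.$$

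\medskip\noindent
{\bf (F2) Transversality} (\cite{MS}, \cite{OZ}, \cite[Theorem A]{W}). For generic $J$, the tuples of distinct simple curves in a common fiber form manifolds of the expected dimension. So do the tuples together with a point of intersection of two of the curves. Good curves are dense among the simple curves with $c_1\geq0$.

Let us explain how the last assertion follows from the cited results, which concern a single fiber. A simple curve becomes embedded after a small change of $J$ and of the curve. If $c_1\geq0$, it then becomes regular in its fiber after a small change of its normal operator. Fix an open set $O$ of simple maps with $c_1\geq0$. The $J$ for which $O$ contains such a regular curve, together with the interior of the set of $J$ for which $O$ contains no curve, therefore form an open dense set. Letting $O$ run through a countable basis, we see that for generic $J$ the moduli space projects submersively to $B$ on a dense set. We may also require that the cited theorems apply to the fibers over a countable dense subset of $B$.

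\medskip\noindent
{\bf (F3) Isolation.} Let $mC$ be a good cycle. For almost complex structures near the given one, every cycle near $mC$ is $mC'$ with $C'$ smoothly close to $C$. For a super-rigid curve this is \cite[Appendix B]{W}, which applies by Lemma 4.1. For $m=1$ it is a consequence of Allard's theorem \cite{Al}, as in \cite{DIW}.

Thus $\cZ_A$ is a $d$-manifold near a good cycle $z$. Let $\theta_z\in H_c^d$ be the class of the point $z$, supported in an arbitrarily small ball. When $c_1(A)=0$, we orient the ball by its projection to $B$. By (F1), the series
$$\GW_m(C)=\GW_A(\theta_{mC})$$
is then the contribution of the degree $m$ covers of $C$ to the invariants of its fiber. It is unchanged by small deformations.

\medskip\noindent
{\bf (F4) Local contributions.} If $C$ is good of genus $h$ and $c_1(C)>0$, then by \cite{P} and \cite{Z}
\begin{equation}\label{ghost}
\GW_{[C]}(\theta_C)=\pm\Big(\frac{\sin(u/2)}{u/2}\Big)^{c_1(C)}\Big(2\sin\frac u2\Big)^{2h-2}.
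\end{equation}
If $C$ is elementary of genus $h$, then by \cite[\S3]{IP} and \cite{BP}
\begin{equation}\label{hook}
\exp\sum_{m\geq1}\GW_m(C)q^m=\sum_\lambda q^{|\lambda|}\prod_{x\in\lambda}\Big(2\sin\frac{\ell(x)u}2\Big)^{2h-2}.
\end{equation}
Here $\lambda$ runs over all partitions, and $\ell(x)$ is the hook length of the box $x$.

\begin{stm}{Lemma 4.2}
Let $J$ be generic, and let $\U\subset\cZ_A$ be open. Suppose that every component of every cycle in $\U$ has $c_1\geq0$. Then $H_c^d(\U)$ is generated by the classes $\theta_z$ of the good cycles $z\in\U$.
\end{stm}

\begin{pf}
We use induction on the number of values of $c$ on $\U$. The set $S\subset\U$ where $c$ is least is closed, so there is an exact sequence
\begin{equation}\label{exact}
H_c^d(\U-S)\to H_c^d(\U)\to H_c^d(S).
\end{equation}
It is enough to show that the $\theta_z$ with $z\in S$ generate $H_c^d(S)$.

By Lemma 4.1, $S$ is a disjoint union of open and closed pieces, on each of which the multiplicities, classes and genera are constant. Each piece has the topology of smooth convergence. By (F2), a piece with $r\geq2$ has dimension at most $\dim B+2\sum c_1(C_i)-2\leq d-2$. A piece with $r=1$, $m\geq2$ and $c_1>0$ also has dimension less than $d$. These pieces have $H_c^d=0$. The remaining pieces are $d$-manifolds, and each of their components contains a good cycle.
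\end{pf}

Suppose now that $c_1(A)=0$. For $lA'=A$, multiplication of cycles by $l$ is a proper map $[l]:\cZ_{A'}\to\cZ_A$. With $\mu$ the M\"obius function, define
\begin{equation}\label{mob}
\BPS_A(\theta)(u)=\sum_{lA'=A}\frac{\mu(l)}l\,\GW_{A'}([l]^*\theta)(lu).
\end{equation}
Its value on $\theta_{mC}$ is
$$\BPS_m(C)(u)=\sum_{l|m}\frac{\mu(l)}l\,\GW_{m/l}(C)(lu).$$
Let $\cR_a$ be the group of integer combinations of the series $(2\sin\frac u2)^{2g-2}$ with $0\leq g<(a-1)^2$.

\begin{stm}{Lemma 4.3}
If $C$ is elementary and $a$-bounded, then $\BPS_m(C)\in\cR_{ma}$ for all $m$.
\end{stm}

\begin{pf}
Let $h=g(C)$ and $y=e^{iu}$, so that $(2\sin\frac{\ell u}2)^2=2-y^\ell-y^{-\ell}$. If $h=0$, the Cauchy identity for Schur functions shows that the logarithm of (\ref{hook}) is $\sum_lq^l/\big(l(2-y^l-y^{-l})\big)$. So $\BPS_1(C)=(2\sin\frac u2)^{-2}$, and the other series vanish.

Let $h\geq1$. Then (\ref{hook}) has integer coefficients, is symmetric in $y$ and $y^{-1}$, and involves only monomials $y^jq^m$ with $|j|\leq(h-1)m^2$. These monomials are closed under multiplication. Hence (\ref{hook}) is a product $\prod(1-y^jq^m)^{-c_{j,m}}$ over the same range, with integers $c_{j,m}=c_{-j,m}$. Taking logarithms gives $\BPS_m(C)=\sum_jc_{j,m}y^j$. This is an integer polynomial in $2-y-y^{-1}$. By (\ref{genus}), its degree is at most
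$$(h-1)m^2<(a^2-2a)m^2\leq(ma-1)^2-1.$$
\end{pf}

\begin{stm}{Proposition 4.4}
Let $C$ be a super-rigid $a$-bounded curve for some compatible almost complex structure on $V$. Then $\BPS_m(C)\in\cR_{ma}$ for all $m$.
\end{stm}

\begin{pf}
We use induction on $m$, for all $J$, $C$ and $a$ at once. For fixed $m$ and $a$ we use downward induction on $g(C)$, which is bounded by (\ref{genus}).

Take the path $J_t$ of Proposition 3.6. By adding finitely many parameters, extend it to a family whose parametrized moduli space is regular along the arc of curves $(J_t,C)$. Let the base be a small neighborhood of $[0,1]$ in the parameter space. Now perturb the family slightly to make it generic. This has the following consequences.

First, $C$ is regular for $J_0$ and $J_1$, so it gives nearby curves $C_0$ and $C_1$ in the two corresponding fibers. By the implicit function theorem, they are still joined by an arc of curves close to $C$. By (F3) and (F1), the classes $\theta_{mC_0}$ and $\theta_{mC_1}$ are defined. Put $A=m[C]$. The values of $\BPS_A$ on these classes are the series $\BPS_m(C)$ for $J_0$ and for $J_1$ respectively.

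Second, apply Corollary 3.2 to each $J_t$ and use the compactness of $[0,1]$. If the base and the perturbation are small enough, we obtain a tubular neighborhood $U$ of $C$, containing the arc, in which every simple curve of the family of degree $l$ over $C$ is $la$-bounded. All these curves have $c_1=0$.

Let $\U\subset\cZ_A$ be the open set of cycles supported in $U$ whose complexity is at least $c(mC)$. Let $S\subset\U$ be the set where equality holds. The cycles $mC_0$ and $mC_1$ lie in the same connected manifold component of $S$. So, for one choice of sign, $\theta_{mC_0}\pm\theta_{mC_1}$ restricts to zero on $S$. By (\ref{exact}) and Lemma 4.2, it is an integer combination of classes $\theta_{m'C'}$ of good cycles in $\U-S$.

For such a cycle, let $l$ be the degree of $C'$ over $C$, so that $lm'=m$. Either $l\geq2$ and $m'<m$, or $l=1$ and $g(C')>g(C)$. Since $C'$ is $la$-bounded, the induction hypothesis gives
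$$\BPS_{m'}(C')\in\cR_{m'la}=\cR_{ma}.$$
By Lemma 4.3, $\BPS_A(\theta_{mC_1})\in\cR_{ma}$. Therefore $\BPS_A(\theta_{mC_0})\in\cR_{ma}$.
\end{pf}

\begin{stm}{Theorem 4.5}
Let $B$ be closed, and suppose that no fiber of $(Y,J)$ contains a curve with $c_1<0$. Choose $\kappa$ so that every fiber has a barrier with $\eta=\kappa(\omega_1+\omega_2)$. Then Theorem A holds with this $\kappa$.
\end{stm}

\begin{pf}
Such a $\kappa$ exists by Lemma 2.3. The equations (\ref{fano}) and (\ref{cy}) define rational numbers $n_{A,g}$ which do not depend on $J$. So we may fix $A$ and then replace $J$ by a nearby generic structure. By Theorem 2.6 every simple curve $C$ is $\kappa\omega(C)$-bounded. By the compactness in Lemma 4.1, the curves of area at most $\omega(A)$ still have $c_1\geq0$.

We first express the insertions as classes on $\cZ_A$. Let ${\cal S}\subset\cZ_A\times Y$ be the set of pairs $(z,x)$ with $x$ in the support of $z$. The projection $\pi:{\cal S}\to\cZ_A$ is proper with two-dimensional fibers, so $R^j\pi_*\Z=0$ for $j>2$. Evaluation on the cycle $z$ defines a map of sheaves $R^2\pi_*\Z\to\Z$, by the remark after Lemma 4.1. This gives an integration along the fibers of $\pi$. Applying it to the pull-back of $\alpha\in H^j(Y)$, we obtain a class $\bar\alpha\in H^{j-2}(\cZ_A)$.

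By construction $[l]^*\bar\alpha=l\bar\alpha$. The pull-back of $\bar\alpha$ to the space of stable maps is the integral of $\alpha$ along the universal curve. Let $\theta\in H^d(\cZ_A)$ be the degree $d$ part of $\bar\alpha_1\cdots\bar\alpha_k$. Since the virtual class is compatible with forgetting marked points,
$$\sum_g\Psi^Y_{(A,g,k)}(\alpha_1,\dots,\alpha_k)u^{2g-2}=\GW_A(\theta).$$
The space $\cZ_A$ is compact. By Lemma 4.2, $\theta$ is an integer combination of classes of good cycles.

If $c_1(A)>0$, these cycles are curves of class $A$ and of genus less than $(\kappa\omega(A)-1)^2$. The theorem follows from (\ref{ghost}).

If $c_1(A)=0$, M\"obius inversion of (\ref{mob}) and the relation $[l]^*\bar\alpha=l\bar\alpha$ show that (\ref{cy}) is equivalent to
$$\BPS_A(\theta)=\sum_gn_{A,g}\Big(2\sin\frac u2\Big)^{2g-2}.$$
For a good cycle $mC$ of class $A$, Proposition 4.4 with $a=\kappa\omega(C)$ gives $\BPS_m(C)\in\cR_{\kappa\omega(A)}$. Hence $\BPS_A(\theta)\in\cR_{\kappa\omega(A)}$. This is both the integrality and the vanishing (\ref{main}).
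\end{pf}

\section{Equivariant BPS numbers}

Let a compact connected group $G$ act on $(V,\omega)$ in a Hamiltonian way. As in \cite[\S5]{R}, exhaust $BG$ by closed oriented manifolds $BG_j$, and put $Y_j=V\times_GEG_j$. A connection and the moment map extend $\omega$ to a closed form on $Y_j$.

Let $\alpha_1,\dots,\alpha_k\in H^*_G(V,\Z)$ and $\zeta\in H_*(BG_j,\Z)$. The value of $\Psi^G_{(A,g,k)}(\alpha_1,\dots,\alpha_k)$ on $\zeta$ is the invariant of $Y_j$ with the Poincar\'e dual of $\zeta$, pulled back from $BG_j$, as an extra factor in the integrand. It does not depend on $j$.

\begin{stm}{Theorem 5.1}
Suppose that $\dim V=6$ and that $J$ is an invariant compatible almost complex structure with no curve of negative Chern number. Let $\kappa$ be the constant of Lemma 2.3(i) for $(V,\omega,J)$. Then the coefficients $n_{A,g}$ defined from $\Psi^G$ by (\ref{fano}) and (\ref{cy}) take integer values on $H_*(BG,\Z)$, and they vanish for $g\geq(\kappa\omega(A)-1)^2$.
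\end{stm}

\begin{pf}
The structure $J$ induces one on $Y_j$ for which every fiber is isomorphic to $(V,\omega,J)$. So the hypotheses of Theorem 4.5 hold with the same $\kappa$ for all $j$. The proof of that theorem applies to any integral class in $H^d(\cZ_A)$. Apply it to the product of $\bar\alpha_1\cdots\bar\alpha_k$ with the pull-back of the dual of $\zeta$, noting that the latter is unchanged by $[l]^*$.
\end{pf}

\end{document}
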